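\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[plain]{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proofclaim}{\par\noindent{\it Proof of claim}. }{\hfill$\lozenge$\par\addvspace{6pt plus 6pt}}

\newcommand{\cho}{\chi_{\ell}}
\newcommand{\pnt}{\chi_{\mathrm{P}}}
\newcommand{\dipnt}{\vec{\chi}_{\mathrm{P}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\epsilon}{\varepsilon}
\let\leq\leqslant
\let\geq\geqslant

\title{On the ratio between the paint number and the choosability}
\author{Claude}
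\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The \emph{paint number} $\pnt(G)$ of a graph $G$ is the on-line counterpart of its choosability $\cho(G)$: the lists are disclosed one colour at a time, and each colour class must be fixed before the next colour is seen. Answering a question of Zhu, Duraj, Gutowski, and Kozik showed that $\pnt-\cho$ is unbounded, but in their examples the ratio $\pnt/\cho$ tends to $1$. We prove that the ratio is unbounded too, and that the gap can be exponential: for every large $k$, there is a bipartite graph with choosability $O(\ln k)$ and paint number larger than $k$. By a theorem of Alon, this is optimal up to the implied constant. An extension to digraphs uses the random orientation argument that Harutyunyan, Picasarri-Arrieta, and Puig i Surroca used for the list version of the Erd\H{o}s--Neumann-Lara conjecture.

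\medskip

\noindent{\bf Keywords:} paint number, on-line list colouring, list chromatic number, bipartite graphs.
\end{abstract}

\section{Introduction}

The \emph{choosability} $\cho(G)$ of a graph $G$, due to Vizing~\cite{vizing} and to Erd\H{o}s, Rubin, and Taylor~\cite{ERT}, is the least $k$ such that, however each vertex is given a list of $k$ colours, one can pick a colour from every list so that adjacent vertices get different colours.

In 2009, Schauz~\cite{schauz} and Zhu~\cite{zhu} introduced an on-line version of this notion, in the form of a game between \emph{Lister} and \emph{Painter}. Initially, no vertex of $G$ is coloured. In each round, Lister \emph{marks} a non-empty set of uncoloured vertices, and Painter \emph{colours} an independent subset of it. In the \emph{$k$-painting game}, Lister wins if, at the end of some round, an uncoloured vertex has been marked $k$ times; Painter wins if all vertices get coloured before this happens. The \emph{paint number} $\pnt(G)$ is the least $k$ for which Painter has a winning strategy. Given a list assignment, Lister may go through the colours and mark, for each of them, the uncoloured vertices whose lists contain it. Hence $\cho(G)\leq\pnt(G)$.

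Many of the classical upper bounds on the choosability also hold for the paint number~\cite{schauz}, and the two parameters have proved hard to separate. Zhu~\cite{zhu} asked whether their difference can be arbitrarily large. Duraj, Gutowski, and Kozik~\cite{DGK} showed that it can, by proving that
\[
    \pnt(K_{n,n})-\cho(K_{n,n})=\Theta(\ln\ln n).
\]
Both terms on the left are $(1+o(1))\log_2 n$, so this gives graphs with $\pnt\geq\cho+\Omega(\ln\cho)$. We are not aware of any substantially larger gap in the literature (see~\cite{survey} for a recent survey). In particular, the multiplicative form of the question has remained open.

\begin{problem}\label{prob:ratio}
Is there a constant $C$ such that $\pnt(G)\leq C\cdot\cho(G)$ for every graph $G$?
\end{problem}

In the other direction, Alon~\cite{alon} showed that large minimum degree forces large choosability, and it follows that $\pnt$ is at most exponential in $\cho$. We answer Problem~\ref{prob:ratio} in the negative, by showing that this exponential behaviour does occur.

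\begin{theorem}\label{thm:main}
For every large enough integer $k$, there is a bipartite graph $G$ such that
\[
    \cho(G)\leq 10^4\ln k \qquad\text{and}\qquad \pnt(G)>k.
\]
Moreover, $G$ has at most $k^{33k}$ vertices and maximum degree $O(k^3\ln k)$.
\end{theorem}

Lister's strategy in fact wins against a more powerful opponent. For a digraph $D$, define $\dipnt(D)$ through the same game, except that Painter may colour any subset of the marked vertices that induces no directed cycle. This is the on-line counterpart of the list dichromatic number studied in~\cite{HPP}. If $D$ is an orientation of $G$, then $\dipnt(D)\leq\pnt(G)$, and we show that the graph of Theorem~\ref{thm:main} has an orientation $D$ with $\dipnt(D)>k$.

Theorem~\ref{thm:main} is close to optimal, both in terms of the choosability and in terms of the number of vertices.

\begin{corollary}\label{cor:tight}
Let $f(r)$ be the largest paint number of a graph of choosability at most $r$, and let $g(n)$ be the largest value of $\pnt(G)/\cho(G)$ over all graphs $G$ of order $n$. For large $r$ and $n$,
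\[
    \e^{r/10^4}\leq f(r)\leq 2^{(1+o(1))r}
    \qquad\text{and}\qquad
    \Omega\left(\frac{\ln n}{(\ln\ln n)^2}\right)\leq g(n)\leq \ln n+1.
\]
\end{corollary}
\begin{proof}
For the lower bound on $f$, apply Theorem~\ref{thm:main} with $k=\lfloor \e^{r/10^4}\rfloor$. For the one on $g$, apply it with $k=\lfloor \ln n/(33\ln\ln n)\rfloor$, so that $k^{33k}\leq n$, and add isolated vertices.

Every $t$-degenerate graph has paint number at most $t+1$: in each round, Painter picks her independent set greedily along a degeneracy ordering. Thus every graph $G$ has a subgraph of minimum degree at least $\pnt(G)-1$. Saxton and Thomason~\cite{ST}, sharpening Alon's theorem, proved that graphs of average degree $t$ have choosability at least $(1+o(1))\log_2 t$. This gives the upper bound on $f$. The upper bound on $g$ follows from the inequality $\pnt(G)\leq\chi(G)\ln n+1$ of Zhu~\cite{zhu}.
\end{proof}

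We have not tried to optimise the constant $10^4$, and we do not know whether $f(r)=2^{(1-o(1))r}$.

Another question concerns the maximum degree $\Delta$. Alon and Krivelevich~\cite{AK} conjectured that bipartite graphs have choosability $O(\ln\Delta)$, and Yu and Yu~\cite{YY} recently gave a counterexample. Theorem~\ref{thm:main} shows that, in the on-line setting, not even a bound of the form $\Delta^{o(1)}$ holds: there are bipartite graphs with choosability $O(\ln\Delta)$ and paint number at least $\Delta^{1/3-o(1)}$. The kernel method~\cite{schauz} gives $\pnt\leq\lceil\Delta/2\rceil+1$ for all bipartite graphs, and it would be interesting to find the right exponent.

\section{Preliminaries}

Our lower bound on the paint number resembles an argument of Harutyunyan, Picasarri-Arrieta, and Puig i Surroca~\cite{HPP}, which refines that of Alon~\cite{alon}. They take a bipartite graph with a large side $A$ and a small side $B$, make independent random choices at the vertices of $A$, and handle all colourings of $B$ at once by a union bound. Their conclusion is robust: every colouring from the lists creates a large and dense monochromatic subgraph, and a random orientation puts a directed cycle in each of these subgraphs.

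We use their random orientation step for the extension to digraphs. Our construction has a similar robustness, with random neighbourhoods in place of random lists, and we spend it on iteration. Whatever Painter does on $B$, there is a block of $A$ in which almost every vertex is marked and left uncoloured. This block is in turn the large side of another unbalanced graph, and Lister repeats the argument $k$ times. The danger is that the few exceptional vertices of the early steps fill up the block that is reached at the end. Lister can avoid this, because he sees where the exceptions are before he selects the next blocks. A list assignment fixed in advance cannot, and this is the source of the gap.

The resulting graph is in the spirit of the augmented trees of Alon, Kostochka, Reiniger, West, and Zhu~\cite{AKRWZ} and of the layered random graphs of Pyber, R\"odl, and Szemer\'edi~\cite{PRS}. To bound its choosability, we follow the plan of Alon and Krivelevich~\cite{AK} for random bipartite graphs: split the colours at random between the two sides, and deal with the remaining conflicts by degeneracy. A single split is not enough here, so we renew it along the tree by a stopping-time rule, as in the Calder\'on--Zygmund decomposition.

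We need two standard facts. The first can be found in~\cite[Section~2.1]{JLR}.

\begin{lemma}[{\sc Chernoff}]\label{lem:chernoff}
Let $X$ be a sum of independent $\{0,1\}$-valued random variables, with mean $\mu$, and let $0<\epsilon<1$. Then
\[
    \PP\big(X\leq(1-\epsilon)\mu\big)\leq\exp(-\epsilon^2\mu/2)
    \qquad\text{and}\qquad
    \PP(X\geq2\mu)\leq\exp(-\mu/3).
\]
\end{lemma}

\begin{lemma}[\cite{MT}, see also~\cite{HPP}]\label{lem:acyclic}
A uniformly random orientation of a graph of order $n$ and average degree $\Gamma$ is acyclic with probability at most $\big((\Gamma+1)2^{-\Gamma/2}\big)^n$.
\end{lemma}

We also use the bound $\binom{n}{t}\leq(\e n/t)^t$, and the following consequence of it.

\begin{proposition}\label{prop:collide}
Let a set of size $n$ be partitioned into $d$ parts of equal size, and let $1\leq m\leq n$. Make $m$ independent choices of an element, each uniformly from a prescribed part. The probability that no element is chosen exactly once is at most $(2d)^m(m/n)^{m/2}$.
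\end{proposition}
\begin{proof}
We may assume that $m\geq2$. If no element is chosen exactly once, then all choices lie in some set of size $t=\lfloor m/2\rfloor$. Each choice lies in a given such set with probability at most $dt/n$. As $y\mapsto(\e n/y)^y$ is increasing on $(0,n]$, the probability is at most
\[
    \binom{n}{t}\left(\frac{dt}{n}\right)^m
    \leq\left(\frac{2\e n}{m}\right)^{m/2}\left(\frac{dm}{2n}\right)^m
    =\left(\frac{\e d^2m}{2n}\right)^{m/2}
    \leq(2d)^m\left(\frac{m}{n}\right)^{m/2}.\qedhere
\]
\end{proof}

\section{The proof}

Throughout this section, $k$ is a sufficiently large integer, and
\[
    K=k^2,\qquad d=\lceil100k\ln k\rceil,\qquad N=3d\,k^{30k}.
\]
In particular, $\e Kd\leq k^4$, $2kd^2\leq k^4$, and $kd+2\leq k^3$.

Consider the complete $K$-ary rooted tree of depth $k$. We call its vertices \emph{nodes}, and those of depth less than $k$ \emph{inner nodes}. Every node counts as an ancestor and as a descendant of itself. For each leaf $z$, take a set $A_z$ of $N$ vertices. For each inner node $u$, let $A_u$ be the union of the sets $A_z$ over all leaves $z$ descending from $u$, and take a set $B_u$ of
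\[
    n_u=|A_u|/K
\]
new vertices, partitioned into $d$ parts $B_{u,1},\dots,B_{u,d}$ of equal size. Note that $n_u$ is a multiple of $N$, and that $|A_v|=n_u$ for every child $v$ of $u$. Let $A$ be the union of all the sets $A_z$, and $B$ the union of all the sets $B_u$. Then $|A|=NK^k$ and $|B|=|A|/k$, so $|A\cup B|\leq k^{33k}$.

A \emph{slot at $u$} is a triple $(a,u,i)$, where $u$ is an inner node, $a\in A_u$, and $1\leq i\leq d$; we say that $a$ \emph{owns} this slot. Independently for every slot $(a,u,i)$, we join $a$ to a uniformly random vertex of $B_{u,i}$. This defines a bipartite graph $G$ with sides $A$ and $B$, whose edges correspond bijectively to the slots. Every vertex of $A_u$ has exactly $d$ neighbours in $B_u$, and every vertex of $A$ has degree $kd$. Finally, let $D$ be a uniformly random orientation of $G$.

\begin{lemma}\label{lem:random}
With positive probability, all of the following hold.
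\begin{enumerate}[label=(\roman*)]
    \item\label{p:degree} The maximum degree of $G$ is at most $2Kd$.
    \item\label{p:cycle} For every inner node $u$, every child $v$ of $u$, and all sets $S\subseteq A_v$ and $T\subseteq B_u$ of size at least $n_u/(3k)$, the digraph $D[S\cup T]$ contains a directed cycle.
    \item\label{p:sparse} Let $H$ be a non-empty subgraph of $G$ that has, for every inner node $u$, at most $k^{-32}n_u$ edges incident with $B_u$. Then $H$ has a vertex of degree less than $48\ln k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that each property fails with probability $o(1)$ as $k\to\infty$. The degree of a vertex of $B_u$ is binomial with mean $|A_u|d/n_u=Kd$. By Lemma~\ref{lem:chernoff}, property~\ref{p:degree} fails with probability at most $k^{33k}\e^{-Kd/3}=o(1)$.

\begin{claim}
Property~\ref{p:cycle} fails with probability $o(1)$.
\end{claim}
\begin{proofclaim}
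Fix $u$ and $v$, and let $s=n_u/(3k)$, which is an integer with $s\geq3k$. It suffices to consider sets $S$ and $T$ of size exactly $s$. For fixed $S$ and $T$, the number of edges between them is a sum of independent indicators, with mean
\[
    \mu=s\sum_{i=1}^d\frac{|T\cap B_{u,i}|}{n_u/d}=\frac{sd}{3k}\geq33s\ln k.
\]
By Lemma~\ref{lem:chernoff}, there are fewer than $16s\ln k$ such edges with probability at most $\e^{-\mu/8}\leq k^{-4s}$. Otherwise, $G[S\cup T]$ has $2s$ vertices and average degree $\Gamma\geq16\ln k$, so that
\[
    (\Gamma+1)2^{-\Gamma/2}\leq2^{-\Gamma/4}\leq k^{-2}.
\]
In this case, by Lemma~\ref{lem:acyclic}, its orientation is acyclic with probability at most $k^{-4s}$.

There are $\binom{n_u}{s}^2\leq(3\e k)^{2s}\leq k^{3s}$ pairs $(S,T)$. Hence the property fails for $(u,v)$ with probability at most $2k^{-s}\leq2k^{-3k}$. As there are at most $2K^k=2k^{2k}$ pairs $(u,v)$, the claim follows.
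\end{proofclaim}

We turn to~\ref{p:sparse}. Let
\[
    \mathcal{X}=\big\{k^{32\cdot2^j}: 0\leq j\leq\lceil\log_2k\rceil\big\},
\]
so that $|\mathcal{X}|\leq2\ln k$. For a set $F$ of slots, let $m_u(F)$ be the number of slots at $u$ in $F$, and let $S(F)$ be the set of vertices that own a slot of $F$. Given an inner node $w$ and $x\in\mathcal{X}$, we call $F$ a \emph{$(w,x)$-obstruction} if:
\begin{enumerate}[label=(\alph*)]
    \item\label{o:a} every slot of $F$ is at a descendant of $w$;
    \item\label{o:b} $m_u(F)\leq n_u/x$ for every inner node $u$, and $m_w(F)>n_w/x^2$;
    \item\label{o:c} $|F|\geq24|S(F)|$;
    \item\label{o:d} no vertex of $B$ is incident with exactly one of the edges that correspond to $F$.
\end{enumerate}
Only the last condition depends on the random choices.

\begin{claim}
The probability that there is a $(w,x)$-obstruction for some $w$ and $x$ is $o(1)$.
\end{claim}
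\begin{proofclaim}
Fix $w$ and $x$. We count the sets $F$ satisfying \ref{o:a}--\ref{o:c} with $|F|=m$ and $|S(F)|=s$. We have $S(F)\subseteq A_w$ and
\[
    s\geq\frac{m_w(F)}{d}>\frac{|A_w|}{Kdx^2},
\]
so there are at most $(\e Kdx^2)^s\leq x^{3s}\leq x^{m/8}$ choices for $S(F)$. Given $S(F)$, there are at most $\binom{kds}{m}\leq(kd)^m$ choices for $F$, because $s\leq m/24$.

Slots at distinct nodes are independent. By Proposition~\ref{prop:collide} and~\ref{o:b}, each such $F$ thus satisfies~\ref{o:d} with probability at most $(2d)^mx^{-m/2}$. Since $2kd^2\leq k^4\leq x^{1/8}$, the expected number of $(w,x)$-obstructions of size $m$, summed over all $s\leq m$, is at most
\[
    m\cdot\big(x^{1/8}\cdot2kd^2\cdot x^{-1/2}\big)^m\leq m\,x^{-m/4}\leq x^{-m/5}.
\]
Moreover, \ref{o:b} gives $m\geq1$ and $x^{2m}\geq x^2m>n_w\geq N$. Summing a geometric series over the integers $m$ with $x^m>\sqrt N$, we find that a $(w,x)$-obstruction exists with probability at most $2N^{-1/10}\leq2k^{-3k}$. There are at most $k^{2k}\cdot2\ln k$ pairs $(w,x)$, and the claim follows.
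\end{proofclaim}

It remains to check that~\ref{p:sparse} holds when there is no obstruction. Suppose that $H$ is as in~\ref{p:sparse} and has minimum degree at least $48\ln k$. Identify its edges with slots, and let $S=V(H)\cap A$. Let $m_u$ be the number of edges of $H$ at $u$. If $m_u\geq1$, then $k^{-33k}\leq m_u/n_u\leq k^{-32}$, so there is a unique $x\in\mathcal{X}$ such that
\[
    x^{-2}<m_u/n_u\leq x^{-1}.
\]
We call $x$ the \emph{type} of $u$. Since $H$ has at least $48\ln k\cdot|S|\geq24|\mathcal{X}||S|$ edges, there is some $x$ such that at least $24|S|$ of them are at nodes of type $x$.

Let $w_1,\dots,w_q$ be the nodes of type $x$ that have no other ancestor of type $x$. Let $F_i$ be the set of edges of $H$ at descendants of $w_i$ of type $x$. The sets $S(F_i)\subseteq S\cap A_{w_i}$ are pairwise disjoint, and $\sum_i|F_i|\geq24|S|$. Therefore $|F_i|\geq24|S(F_i)|$ for some $i$. This set $F_i$ satisfies \ref{o:a}--\ref{o:c} with $w=w_i$. It also satisfies~\ref{o:d}: if a vertex of $B$ is incident with an edge of $F_i$, then all its edges in $H$ belong to $F_i$, and there are at least two of them. So $F_i$ is an obstruction, a contradiction.
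\end{proof}

For the rest of the paper, $G$ and $D$ are fixed and satisfy the conclusion of Lemma~\ref{lem:random}. We first give Lister's strategy.

\begin{lemma}\label{lem:lister}
Lister wins the $k$-painting game on $D$, that is, $\dipnt(D)>k$.
\end{lemma}

\begin{proof}
Let $\epsilon_0=0$ and $\epsilon_{j+1}=\frac{k}{k-1}\epsilon_j+\frac{1}{3k}$. Then
\[
    \epsilon_k=\frac{1}{3k}\sum_{j=0}^{k-1}\left(1+\frac{1}{k-1}\right)^j\leq\frac{\e}{3}<1.
\]
We say that Lister \emph{holds} a node $u$ of depth $j$ if:
\begin{itemize}
    \item for every inner descendant $v$ of $u$, no vertex of $B_v$ has been marked;
    \item every uncoloured vertex of $A_u$ has been marked exactly $j$ times; and
    \item at most $\epsilon_j|A_u|$ vertices of $A_u$ are coloured.
\end{itemize}
Lister holds the root at the start of the game. If he holds a leaf $z$, then $A_z$ contains an uncoloured vertex that has been marked $k$ times, and he has won. So it suffices to show that, if he holds an inner node $u$ of depth $j$, then he can either win or come to hold a child of $u$.

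Order the children $v_1,\dots,v_K$ of $u$ so that the proportion $c_i$ of coloured vertices in $A_{v_i}$ is non-decreasing in $i$. The average of the $c_i$ is at most $\epsilon_j$. Hence, for every $i\leq k$,
\[
    c_i\leq c_k\leq\frac{K}{K-k+1}\,\epsilon_j\leq\frac{k}{k-1}\,\epsilon_j.
\]
For $i=1,\dots,k$ in turn, Lister marks all the uncoloured vertices of $B_u\cup A_{v_i}$. He stops as soon as Painter colours at least $n_u/k$ vertices of $B_u$ in a single round.

If she never does, then after these $k$ rounds some vertex of $B_u$ is still uncoloured. It has been marked $k$ times, and Lister wins. Suppose instead that she does so in the round of $v_i$. The set that she colours in this round is acyclic, so by Lemma~\ref{lem:random}\ref{p:cycle} it contains fewer than $n_u/(3k)=|A_{v_i}|/(3k)$ vertices of $A_{v_i}$. No vertex of $A_{v_i}$ was marked in the rounds of $v_1,\dots,v_{i-1}$. Thus the proportion of coloured vertices in $A_{v_i}$ is now at most $c_i+\frac{1}{3k}\leq\epsilon_{j+1}$, and each uncoloured vertex of $A_{v_i}$ has been marked exactly $j+1$ times. As no vertex of $B\setminus B_u$ was marked in these rounds, Lister holds $v_i$.
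\end{proof}

\begin{remark}
If the $k$ children had to be named before the game, the factor $\frac{k}{k-1}$ in this proof would become $K$, and the estimate would be lost after a bounded number of steps.
\end{remark}

We now bound the choosability. The next lemma shrinks the lists by a constant factor so that, at every node of the tree simultaneously, almost all conflicts disappear. Let
\[
    r=\lceil8100\ln k\rceil\qquad\text{and}\qquad\delta=k^{-36}.
\]

\begin{lemma}\label{lem:sublists}
Let $L$ assign a list of $r$ colours to each vertex of $G$. Then there are lists $L'(y)\subseteq L(y)$, for $y\in V(G)$, each of size at least $r/9$, with the following property. For every inner node $u$, at most $2\delta|A_u|$ vertices $a\in A_u$ have a neighbour $b\in B_u$ with $L'(a)\cap L'(b)\neq\emptyset$.
\end{lemma}

\begin{proof}
Working down from the root, we declare some nodes to be \emph{pivots}. Each pivot $w$ comes with a list $M_w(a)\subseteq L(a)$ of size at least $r/3$ for every $a\in A_w$. The root is a pivot, and its lists are the lists $L(a)$.

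Let $w$ be a pivot and $P$ a set of colours. We say that $a\in A_w$ is \emph{bad} for $P$ if
\[
    |L(a)\setminus P|<r/3,\qquad\text{or}\qquad|M_w(a)\setminus P|<r/9,
\]
or $a$ has a neighbour $b$ in $G$ with $|L(b)\cap P|<r/3$.

\begin{claim}
There is a set $P$ for which at most $\delta^2|A_w|$ vertices of $A_w$ are bad.
\end{claim}
\begin{proofclaim}
Put each colour in $P$ independently with probability $1/2$. Let $Q$ be a set of at least $r/3$ colours. By Lemma~\ref{lem:chernoff} with $\epsilon=1/3$, each of the events $|Q\cap P|<|Q|/3$ and $|Q\setminus P|<|Q|/3$ has probability at most
\[
    \e^{-|Q|/36}\leq\e^{-r/108}\leq k^{-75}.
\]
Since each vertex of $A$ has $kd$ neighbours, it is bad with probability at most $(kd+2)k^{-75}\leq\delta^2$. The claim follows by taking expectations.
\end{proofclaim}

Let $P_w$ be such a set, and let $Z_w\subseteq A_w$ be the set of vertices that are bad for it. A descendant $v$ of $w$ is \emph{$w$-heavy} if $|Z_w\cap A_v|>\delta|A_v|$; note that $w$ itself is not $w$-heavy. The \emph{successors} of $w$ are the $w$-heavy nodes $v$ such that no other node on the path from $w$ to $v$ is $w$-heavy. The corresponding sets $A_v$ are pairwise disjoint, so
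\begin{equation}\label{eq:successors}
    \sum_{v\text{ successor of }w}|A_v|\leq\frac{|Z_w|}{\delta}\leq\delta|A_w|.
\end{equation}
We declare each successor $v$ of $w$ to be a pivot and, for $a\in A_v$, we set
\[
    M_v(a)=\begin{cases}L(a)\setminus P_w&\text{if }a\notin Z_w,\\ L(a)&\text{if }a\in Z_w.\end{cases}
\]
These lists have size at least $r/3$, so we can treat $v$ in the same way. The process ends, because successors are deeper than the pivot they come from.

Along any path down from the root, each pivot other than the root is a successor of the previous pivot. For a node $u$, let $\pi(u)$ be the deepest pivot among its ancestors. For $a\in A$, let $\pi(a)=\pi(z)$, where $z$ is the leaf with $a\in A_z$. For $a\in A$ and $w=\pi(a)$, we define
\[
    L'(a)=\begin{cases}M_w(a)\setminus P_w&\text{if }a\notin Z_w,\\ M_w(a)&\text{if }a\in Z_w.\end{cases}
\]
For $b\in B_u$, we let $L'(b)=L(b)\cap P_{\pi(u)}$ if this set has size at least $r/3$, and $L'(b)=L(b)$ otherwise. All these lists have size at least $r/9$.

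Now fix an inner node $u$, and let $w=\pi(u)$. Let $Y$ be the set of vertices $a\in A_u$ such that $\pi(a)$ is neither $w$ nor a successor of $w$.

\begin{claim}
We have $|Z_w\cap A_u|\leq\delta|A_u|$ and $|Y|\leq\delta|A_u|$.
\end{claim}
\begin{proofclaim}
If $u$ were $w$-heavy, then the path from $w$ to $u$ would contain a successor of $w$, contrary to $w=\pi(u)$. This proves the first inequality.

Every $a\in Y$ lies in $A_{v'}$ for some successor $v'$ of a successor $v$ of $w$. The sets $A_u$ and $A_v$ intersect, and $v$ is not an ancestor of $u$, so $A_v\subseteq A_u$. By~\eqref{eq:successors} applied to the pivot $v$, we have $|Y\cap A_v|\leq\delta|A_v|$. Summing over the successors $v$ of $w$ with $A_v\subseteq A_u$ gives the second inequality.
\end{proofclaim}

Let $a\in A_u\setminus(Z_w\cup Y)$, and let $b\in B_u$ be a neighbour of $a$. Since $a$ is not bad for $P_w$, we have $|L(b)\cap P_w|\geq r/3$, and so $L'(b)\subseteq P_w$. If $\pi(a)=w$, then $L'(a)=M_w(a)\setminus P_w$. Otherwise, $\pi(a)$ is a successor $v$ of $w$, and $L'(a)\subseteq M_v(a)=L(a)\setminus P_w$. In both cases $L'(a)\cap L'(b)=\emptyset$. Together with the last claim, this proves the lemma.
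\end{proof}

Since $\pnt(G)\geq\dipnt(D)$, the following statement implies Theorem~\ref{thm:main}.

\begin{theorem}
For every large enough integer $k$, there are a bipartite graph $G$, with at most $k^{33k}$ vertices and maximum degree at most $201k^3\ln k$, and an orientation $D$ of $G$ such that $\cho(G)\leq\lceil8100\ln k\rceil$ and $\dipnt(D)>k$.
\end{theorem}

\begin{proof}
Take $G$ and $D$ as above. We have already bounded the order of $G$. The maximum degree is bounded by Lemma~\ref{lem:random}\ref{p:degree}, and $\dipnt(D)>k$ by Lemma~\ref{lem:lister}.

Let $L$ assign a list of $r$ colours to each vertex, and let $L'$ be given by Lemma~\ref{lem:sublists}. Let $H$ be the spanning subgraph of $G$ formed by the edges $ab$ with $L'(a)\cap L'(b)\neq\emptyset$. For every inner node $u$, the number of edges of $H$ incident with $B_u$ is at most
\[
    d\cdot2\delta|A_u|=2Kd\cdot k^{-36}n_u\leq k^{-32}n_u.
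\]
The same bound holds for all subgraphs of $H$. By Lemma~\ref{lem:random}\ref{p:sparse}, every non-empty subgraph of $H$ therefore has a vertex of degree less than $48\ln k\leq r/9$. So $H$ can be properly coloured from the lists $L'$ by the greedy algorithm. The two ends of any edge of $G$ outside $H$ have disjoint lists in $L'$, so this colouring is also proper for $G$. Hence $\cho(G)\leq r$.
\end{proof}

\end{document}
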